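\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
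\newcommand{\ee}{\varepsilon}
\newcommand{\qi}{\mathrm{i}}

\title[On the Brown measure of $x+\qi y$]{On the Brown measure of $x+\qi y$,\\ with $x,y$ arbitrary free selfadjoint elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $x,y$ be freely independent, non-scalar selfadjoint operators with finite logarithmic moments. We determine the Brown measure of $x+\qi y$. Its mass at a point $s+\qi t$ is $\max\{\mu_x(\{s\})+\mu_y(\{t\})-1,0\}$. Unless both $\mu_x$ and $\mu_y$ are two-point distributions, all the remaining mass is given by an explicit, strictly positive, real analytic density on an explicit open set $\cM$, and for bounded $x,y$ the support equals the spectrum. For $y$ free Poisson, this removes the hypothesis on $x$ from a theorem of Lehner, Nica, Szpojankowski and Zhong, and proves their conjecture on the boundary of $\cM$. For bounded $x,y$ we also prove that the Brown measure is the limit eigenvalue distribution of the unitarily invariant matrix model.
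\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Brown measure \cite{Brown,HS} extends the eigenvalue distribution of a matrix to non-normal operators in a $W^*$-probability space. A basic problem is to find it for $x+\qi y$, where $x$ and $y$ are selfadjoint and freely independent. Jarosz and Nowak \cite{JN} proposed a non-rigorous algorithm for this problem, and Belinschi, \'Sniady and Speicher \cite{BSS} showed how to compute regularized Brown measures by matrix-valued subordination.

The Brown measure itself has been found for particular choices of $y$. The semicircular case is due to Hall and Ho \cite{HH}, and to Ho \cite{Ho} when $x$ is unbounded. Zhou \cite{Z1} treated two-point distributions for both $x$ and $y$, and studied heuristics for finitely supported distributions in \cite{Z2}. The work closest to ours is that of Lehner, Nica, Szpojankowski and Zhong \cite{LNSZ}, where $y$ is free Poisson. Under an assumption on the distribution of $x$, they find the density on an open set $\cM$ and the atoms outside $\cl(\cM)$. They conjecture that the boundary of $\cM$ has measure zero, and they leave open whether the density is strictly positive.

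In this paper both distributions are arbitrary. Our framework is as follows.
\begin{itemize}
\item $(\cA,\varphi)$ is a $W^*$-probability space, with $\varphi$ a faithful normal trace.
\item $x,y$ are freely independent selfadjoint operators affiliated with $\cA$. Their distributions are denoted by $\mu_1,\mu_2$. Neither is a point mass, and $\int\log(1+|u|)\,d\mu_j(u)<\infty$.
\item $a=x+\qi y$, and $\mu_a$ is the Brown measure of $a$.
\end{itemize}
The logarithmic moment is the usual condition for defining $\mu_a$. If $x$ or $y$ is a scalar, then $a$ is normal and there is nothing to compute.

\subsection{The reparametrization $h:\cD\to\cM$}
For $j=1,2$ and $w\in\bC^+$ put
\[
G_j(w)=\int\frac{d\mu_j(u)}{w-u},\qquad F_j=\frac1{G_j},\qquad
\theta_j(w)=\frac{\Im w}{\Im F_j(w)}\in(0,1),
\]
\[
h_j(w)=w-\theta_j(w)F_j(w)\in\bR,\qquad
\Lambda_j(w)=\frac{F_j'(w)}{1-\theta_j(w)F_j'(w)}.
\]
The last denominator never vanishes, by \eqref{eq:Lambda} below. Given a pair $(w_1,w_2)$, functions with index $j$ are evaluated at $w_j$, and we name real and imaginary parts by
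\[
G_j=\xi_j-\qi\eta_j,\qquad \Lambda_j=P_j+\qi Q_j,\qquad P=P_1+P_2 .
\]

\begin{definition}
We put
\[
\cD=\bigl\{(w_1,w_2)\in\bC^+\times\bC^+ :\ \theta_1+\theta_2=1,\ \ |G_1|=|G_2|,\ \ |\xi_2|<\eta_1\bigr\},
\]
\[
h(w_1,w_2)=h_1(w_1)+\qi\,h_2(w_2),\qquad \cM=h(\cD)\subseteq\bC .
\]
\end{definition}

The definition is symmetric in $x$ and $y$, since $|G_1|=|G_2|$ implies
\begin{equation}\label{eq:sym}
\eta_1^2-\xi_2^2=|G_1|^2-\xi_1^2-\xi_2^2=\eta_2^2-\xi_1^2 .
\end{equation}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
$1^o$ For every $s+\qi t\in\bC$,
\[
\mu_a(\{s+\qi t\})=\max\{\mu_1(\{s\})+\mu_2(\{t\})-1,\,0\}.
\]
Suppose now that
\begin{equation}\label{eq:H}
\text{at least one of $\supp\mu_1$, $\supp\mu_2$ has more than two points.}\tag{H}
\end{equation}

\noindent $2^o$ The set $\cM$ is open, $h:\cD\to\cM$ is a bijection with real analytic inverse, and $P>0$ on $\cD$.

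\noindent $3^o$ The measure $\mu_a$ is the sum of the finitely many atoms in $1^o$ and of $1_{\cM}f\,ds\,dt$, where
\begin{equation}\label{eq:density}
f(s,t)=\frac1{2\pi}\left[P(\eta_1^2-\xi_2^2)+\frac{(Q_1\eta_1-P_2\xi_1)^2+(Q_2\eta_2-P_1\xi_2)^2}{P}\right]
\end{equation}
and the right-hand side is evaluated at $h^{-1}(s+\qi t)$. The function $f$ is real analytic and strictly positive on $\cM$, and $2\pi f=\partial_s\xi_1+\partial_t\xi_2$.

\noindent $4^o$ If $x$ and $y$ are bounded, then
\[
\spec(a)=\supp\mu_a=\cl(\cM)\cup\{\text{atoms of }\mu_a\}.
\]
\end{theorem}

\begin{remark}
Hypothesis \eqref{eq:H} is necessary for $3^o$. If it fails, then after a translation $x^2$ and $y^2$ are scalars. So $a^2=x^2-y^2+\qi(xy+yx)$ has its spectrum on a vertical line, and $\mu_a$ is carried by a (possibly degenerate) hyperbola. This is exactly the case computed in \cite{Z1}. Together with that paper, Theorem~\ref{thm:main} therefore covers every pair $(\mu_1,\mu_2)$. Parts $1^o$ and $3^o$ are non-normal counterparts of the results of Bercovici and Voiculescu \cite{BV} and of Belinschi \cite{Bel} on $x+y$.
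\end{remark}

\subsection{The free Poisson case, and the matrix model}
We recall the parametrization used in \cite{LNSZ}. For $\alpha,\beta\in\bR$ and $\delta>0$ let
\[
\mathsf S=\int\frac{(\alpha-u)\,d\mu_1(u)}{(\alpha-u)^2+\beta^2+\delta^2},\qquad
\mathsf T=\int\frac{d\mu_1(u)}{(\alpha-u)^2+\beta^2+\delta^2},
\]
and $\mathsf D=\delta^2\mathsf T^2+\mathsf S^2+(1-\beta\mathsf T)^2$. Let $\cD_p$ be the set of $\alpha+\qi\beta$ for which the equation $\mathsf D=p\mathsf T$ has a solution $\delta>0$. That solution is unique \cite[Section 1.2]{LNSZ}, and we use it to define $h_p(\alpha+\qi\beta)=\alpha-\mathsf S/\mathsf T+\qi/\mathsf T$.

\begin{corollary}\label{cor:poisson}
Let $y$ be free Poisson of parameter $p>0$, and let $x$ be any bounded non-scalar selfadjoint element free from $y$. Then $h_p$ is a bijection from $\cD_p$ onto $\cM$. The measure $\mu_a$ consists of an atom of mass $\mu_1(\{s\})-p$ at each $s\in\bR$ with $\mu_1(\{s\})>p$, and of the density
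\[
f(s,t)=\frac1{2\pi}\left[\frac1t\left(\frac{\partial\alpha}{\partial s}+\frac{\partial\beta}{\partial t}\right)-\frac1t-\frac\beta{t^2}\right]>0,
\qquad \alpha+\qi\beta=h_p^{-1}(s+\qi t),
\]
on $\cM$. There is no other mass.
\end{corollary}

Under the assumption made in \cite{LNSZ}, the atoms just listed are shown there to lie outside $\cl(\cM)$. So the boundary of $\cM$ has Brown measure zero, as conjectured.

Our second theorem shows that \eqref{eq:density} describes the eigenvalues of large matrices. Its proof does not use selfadjointness, so we state it for general sums.

\begin{theorem}\label{thm:rm}
For $j=1,2$ let $A_{j,N}\in M_N(\bC)$ be deterministic matrices with uniformly bounded norms, converging in $*$-moments to a non-scalar element $a_j\in\cA$. Take $a_1,a_2$ to be $*$-free, and let $U_N$ be a Haar unitary matrix. Then the empirical eigenvalue distribution of $A_{1,N}+U_NA_{2,N}U_N^*$ converges weakly, in probability, to $\mu_{a_1+a_2}$.
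\end{theorem}

For $a_1=x$ and $a_2=\qi y$ with two-point distributions, convergence is due to Zhou (see the account in \cite{Z2}). For polynomials in Gaussian matrices it was proved by Han \cite{Han} in the Ginibre case, and by Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} in the GUE case. The latter paper also proves that support and spectrum coincide for polynomials in free semicircular elements. These results do not cover arbitrary pairs of distributions.

\subsection{A worked example: $x$ and $y$ standard Cauchy}
Here $F_j(w)=w+\qi$. On $\cD$ the equations $h_1=s$, $h_2=t$ give $F_1=(s+\qi)/\theta_2$ and $F_2=(t+\qi)/\theta_1$. The condition $|F_1|=|F_2|$ then gives $\theta_2=\sqrt{1+s^2}/(\sqrt{1+s^2}+\sqrt{1+t^2})$. One obtains
\[
\cM=\{s+\qi t:|st|<1\},\qquad
f=\frac1{2\pi}(\partial_s^2+\partial_t^2)\log\bigl(\sqrt{1+s^2}+\sqrt{1+t^2}\bigr).
\]

\subsection{Comments on the method, and organization of the paper}
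As in \cite{BSS,LNSZ}, we start from subordination for the hermitization of $a$. The approach of \cite{LNSZ} depends on an explicit left inverse of one subordination function. We keep both subordination functions instead, and regard them as a solution of a system of equations in $\bR^3$. The Cauchy--Schwarz argument used in \cite{Biane,LNSZ} to prove injectivity extends to this system. The main estimate is Proposition~\ref{prop:bound}, which bounds the second derivatives of the logarithmic potential up to the boundary of $\cM$. It lets us exclude mass on that boundary without knowing anything about its geometry.

Section~\ref{sec:back} contains background, and Section~\ref{sec:system} studies the system. Section~\ref{sec:density} computes the density, and Section~\ref{sec:outside} treats the complement of $\cM$. Section~\ref{sec:atoms} finds the atoms and the spectrum, and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:poisson}. Section~\ref{sec:rm} proves Theorem~\ref{thm:rm}.

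\section{Background}\label{sec:back}

\subsection{Brown measure}
For $z=s+\qi t$ and $\ee>0$ put
\[
L(z,\ee)=\tfrac12\varphi\bigl(\log(|z-a|^2+\ee^2)\bigr).
\]
We also regard $L$ as a function of $Z=(s,t,\ee)\in\bR^3$. The following facts are in \cite[Section 2]{HS}. The function $L(\cdot,\ee)$ is smooth and subharmonic. As $\ee\downarrow0$ it decreases to a subharmonic function $L(z)$, and $\mu_a=\frac1{2\pi}\nabla^2L$. Hence the measures $\mu_{a,\ee}=\frac1{2\pi}\nabla_z^2L(\cdot,\ee)$ converge vaguely to $\mu_a$. The Fuglede--Kadison determinant $\Delta$ is multiplicative on operators with a finite logarithmic moment.

\subsection{The Nevanlinna representation}
In this subsection we drop the index $j$. The function $k(w)=F(w)-w$ has a representation
\[
k(w)=\gamma+\int\Bigl(\frac1{u-w}-\frac u{1+u^2}\Bigr)d\sigma(u),\qquad \gamma\in\bR,
\]
where $\sigma$ is a nonzero positive measure with $\int(1+u^2)^{-1}d\sigma<\infty$. The measure $\sigma$ is a point mass exactly when $\mu$ is a two-point distribution. Put
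\[
T(w)=\int\frac{d\sigma(u)}{|u-w|^2}\in(0,\infty],\qquad
k[w,w']=\int\frac{d\sigma(u)}{(u-w)(u-w')}.
\]
We use the integral formula to define $k(w)$ and $F(w)=w+k(w)$ at every $w\in\bC$ with $T(w)<\infty$. At such points we put $\theta=1/(1+T)$. This agrees with the earlier definition, because $\Im k(w)=T(w)\Im w$. We have
\begin{equation}\label{eq:CS}
k(w)-k(w')=(w-w')\,k[w,w'],\qquad |k[w,w']|^2\le T(w)T(w').
\end{equation}

\begin{lemma}\label{lem:nev}
$1^o$ If $w_n\to w$ and $T(w_n)$ is bounded, then $T(w)\le\liminf T(w_n)$, $k(w_n)\to k(w)$ and $k[w_n,w]\to k[w,w]$.

\noindent $2^o$ Let $T(w),T(w')<\infty$. Suppose either that $k[w,w']=T(w)=T(w')$, or that $|k[w,w']|^2=T(w)T(w')$ and $\sigma$ is not a point mass. Then $w'=\overline w$.

\noindent $3^o$ A real number $s$ is an atom of $\mu$ if and only if $T(s)<\infty$ and $F(s)=0$. In that case $\mu(\{s\})=\theta(s)$.
\end{lemma}

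\begin{proof}
$1^o$ The first two claims follow from Fatou's lemma and \eqref{eq:CS}. The functions $(u-w_n)^{-1}$ are bounded in $L^2(\sigma)$ and converge almost everywhere. Hence they converge weakly, which gives the third claim.

$2^o$ Equality in the Cauchy--Schwarz inequality makes $(u-\overline{w'})/(u-w)$ constant $\sigma$-almost everywhere. In the first case the constant is $1$. In the second case this function takes the same value at two points. Either way $\overline{w'}=w$.

$3^o$ As $r\downarrow0$ we have $\qi r/F(s+\qi r)\to\mu(\{s\})$ and $\Im F(s+\qi r)/r\uparrow 1+T(s)$. This proves the direct implication and the formula. Conversely, if $T(s)<\infty$ and $F(s)=0$, then $F(s+\qi r)/(\qi r)=1+k[s+\qi r,s]\to1+T(s)$.
\end{proof}

\section{The subordination system}\label{sec:system}

Let $e_1,e_2,e_3$ be the standard basis of $\bR^3$. For $j\in\{1,2\}$ write $v\in\bR^3$ as $v_je_j+v^\perp$, with $v^\perp$ orthogonal to $e_j$, and put $\pi_j(v)=v_j+\qi|v^\perp|$. If $w=\pi_j(v)$ satisfies $T_j(w)<\infty$, define
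\[
K_j(v)=\Re k_j(w)\,e_j+T_j(w)\,v^\perp .
\]
Then $\pi_j(K_j(v))=k_j(w)$ and $\pi_j(v+K_j(v))=F_j(w)$. For two such vectors $v,v'$, with primes marking quantities attached to $v'$, expanding the squares gives
\begin{equation}\label{eq:two}
|K_j(v)-K_j(v')|^2-T_jT_j'|v-v'|^2=|w-w'|^2\bigl(|k_j[w,w']|^2-T_jT_j'\bigr)\le0 .
\end{equation}

\begin{definition}
Let $Z=(s,t,\ee)$ with $\ee\ge0$. A \emph{solution at $Z$} is a pair $\omega_1,\omega_2\in\bR^2\times[0,\infty)$ such that, with $w_j=\pi_j(\omega_j)$ and $T_j=T_j(w_j)$,
\begin{equation}\label{eq:system}
T_1T_2\le1,\qquad \omega_1=Z+K_2(\omega_2),\qquad \omega_2=Z+K_1(\omega_1).
\end{equation}
To a solution we attach the vector $\Phi=(\Phi_1,\Phi_2,\Phi_3)=\omega_1+\omega_2-Z$.
\end{definition}

We have $\Phi=\omega_j+K_j(\omega_j)$ for $j=1,2$. Thus $\pi_j(\Phi)=F_j(w_j)$, and the two equations in \eqref{eq:system} give
\begin{equation}\label{eq:coord}
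\begin{gathered}
\omega_1=\bigl(s+(1-\theta_2)\Phi_1,\ \theta_1\Phi_2,\ \theta_1\Phi_3\bigr),\\
\omega_2=\bigl(\theta_2\Phi_1,\ t+(1-\theta_1)\Phi_2,\ \theta_2\Phi_3\bigr),\qquad
(\theta_1+\theta_2-1)\Phi_3=\ee .
\end{gathered}
\end{equation}
Also, $\theta_1+\theta_2-1=\theta_1\theta_2(1-T_1T_2)$. When $T_1T_2=1$, it follows that
\begin{equation}\label{eq:crit}
\omega_1=se_1+\theta_1\Phi,\quad \omega_2=te_2+\theta_2\Phi,\quad
w_1=s+\theta_1F_1,\quad w_2=t+\theta_2F_2 .
\end{equation}

\subsection{Existence}

\begin{lemma}\label{lem:exist}
If $\ee>0$, there is a solution at $Z$ with $\nabla L(Z)=\Phi/|\Phi|^2$.
\end{lemma}

\begin{proof}
Put
\[
B(v)=\begin{bmatrix}\qi v_3&v_1+\qi v_2\\ v_1-\qi v_2&\qi v_3\end{bmatrix},\qquad X=B(e_1)\otimes x,\qquad Y=B(e_2)\otimes y .
\]
Note that $B(v)^{-1}=B(v)^*/|v|^2$. Let $G_X(W)=(\mathrm{id}\otimes\varphi)((W-X)^{-1})$ and $k_X(W)=G_X(W)^{-1}-W$, and similarly for $Y$ and $X+Y$. For $v_3>0$ we have
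\[
G_X(B(v))=B\Bigl(\int\frac{v-ue_1}{|v-ue_1|^2}\,d\mu_1(u)\Bigr)^*.
\]
This gives $k_X(B(v))=B(K_1(v))$. Likewise $k_Y(B(v))=B(K_2(v))$.

Suppose first that $x,y$ are bounded. Then $X,Y$ are free over $M_2(\bC)$. By \cite[Theorem 2.2]{BMS}, the iterates of $W\mapsto B(Z)+k_Y(B(Z)+k_X(W))$, started at any $W$ with $\Im W>0$, converge to a fixed point $\Omega$ with $\Im\Omega>0$, and $G_{X+Y}(B(Z))=G_X(\Omega)$. This map preserves the matrices $B(v)$ with $v_3>0$, so $\Omega=B(\omega_1)$ for some $\omega_1$. With $\omega_2=Z+K_1(\omega_1)$, the two equations in \eqref{eq:system} hold. The last identity in \eqref{eq:coord} gives $T_1T_2<1$, and
\begin{equation}\label{eq:G}
G_{X+Y}(B(Z))=B(\Phi)^{-1}.
\end{equation}

In general, replace $x,y$ by $x1_{[-n,n]}(x)$ and $y1_{[-n,n]}(y)$. This changes $(B(Z)-X-Y)^{-1}$ by an operator of norm at most $2/\ee$, whose range projection has trace tending to $0$. So the left-hand sides of \eqref{eq:G} converge to $G_{X+Y}(B(Z))$, which is invertible. Hence the vectors $\Phi$ converge. By \eqref{eq:coord} the $\omega_j$ are bounded, and their third coordinates are at least $\ee$. The truncated $F_j$ converge locally uniformly on $\bC^+$. A subsequential limit is therefore a solution satisfying \eqref{eq:G}.

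Finally, $L(Z)=\log\Delta(B(Z)-X-Y)$ for the normalized trace on $M_2(\cA)$. By multiplicativity of $\Delta$, the derivative of $L$ in the direction $v$ is
\[
\tfrac12\Re\Tr\bigl(G_{X+Y}(B(Z))B(v)\bigr)=\langle\Phi,v\rangle/|\Phi|^2.\qedhere
\]
\end{proof}

\subsection{Passing to $\ee=0$}
Let $E_\infty$ be the set of $z\in\bC$ for which there is an unbounded sequence of solutions at points $Z_n\to(z,0)$. This set is closed.

\begin{lemma}\label{lem:compact}
$1^o$ On a bounded family of solutions, $T_1$ and $T_2$ are bounded above and away from zero. A limit of solutions at $Z_n\to Z$ is a solution at $Z$.

\noindent $2^o$ The set $E_\infty$ is countable.
\end{lemma}

\begin{proof}
Write $\langle w\rangle=(1+|w|^2)^{1/2}$ and $\Gamma_j=\langle w_j\rangle\sqrt{T_j(w_j)}$. Since $|u-w|\le\langle u\rangle\langle w\rangle$, we have $\Gamma_j^2\ge T_j(\qi)>0$. Together with $T_1T_2\le1$, this gives the bounds in $1^o$. The statement about limits follows from Lemma~\ref{lem:nev} and \eqref{eq:two}.

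For $2^o$, take solutions at $Z_n\to(z,0)$, and omit the index $n$. By symmetry we may suppose that $|w_1|\to\infty$ and $w_2\to w_*\in\bC\cup\{\infty\}$. Applying \eqref{eq:CS} with $w'=\qi$ gives $1+|k_j(w_j)|\le C\Gamma_j$. So \eqref{eq:system} yields
\[
\langle w_1\rangle\le C(1+|k_2(w_2)|)\le C'\Gamma_2,\qquad
\langle w_2\rangle\le C'\Gamma_1,\qquad
\Gamma_1\Gamma_2\le\langle w_1\rangle\langle w_2\rangle .
\]
It follows that $\Gamma_1\le C'\langle w_2\rangle$ and $\Gamma_2\le C'\langle w_1\rangle$. Hence $\Gamma_2\to\infty$, and $|k_2(w_2)|/\Gamma_2$ stays away from $0$. Now
\[
\frac{k_2(w_2)-k_2(\qi)}{\Gamma_2}=\int\frac{w_2-\qi}{\Gamma_2\,(u-w_2)}\cdot\frac{d\sigma_2(u)}{u-\qi}.
\]
The first factor in the integrand is bounded in $L^2(\sigma_2)$, and tends to $0$ at every $u\ne w_*$. It cannot tend to $0$ weakly, so $w_*$ is an atom of $\sigma_2$.

Thus $\omega_2\to w_*e_2$, and $\Gamma_1$ is bounded. The functions $(w_1-\qi)/(u-w_1)$ are then bounded in $L^2(\sigma_1)$, and they tend to $-1$ pointwise. Hence $\sigma_1$ is finite, and $k_1(w_1)$ tends to the real constant $b=k_1(\qi)-\int(u-\qi)^{-1}d\sigma_1(u)$. The equation $Z=\omega_2-K_1(\omega_1)$ gives $z=-b+\qi w_*$. This leaves countably many possibilities for $z$.
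\end{proof}

\begin{lemma}\label{lem:unique}
Under \eqref{eq:H}, there is at most one solution at any $Z$.
\end{lemma}

\begin{proof}
Say that $\sigma_2$ is not a point mass. For two distinct solutions, \eqref{eq:system} and \eqref{eq:two} give
\[
|\omega_2-\omega_2'|^2\le T_1T_1'|\omega_1-\omega_1'|^2,\qquad
|\omega_1-\omega_1'|^2\le T_2T_2'|\omega_2-\omega_2'|^2 .
\]
So both are equalities, and $T_1T_2=T_1'T_2'=1$. Equality in \eqref{eq:two} for $j=2$, together with Lemma~\ref{lem:nev}.$2^o$, forces $w_2=w_2'$, since both points lie in the closed upper half-plane. Hence $T_j=T_j'$ and $\theta_j=\theta_j'$ for $j=1,2$.

By \eqref{eq:crit}, both $w_1$ and $w_1'$ solve $\theta_2w=s+\theta_1k_1(w)$. If they were different, then $k_1[w_1,w_1']=\theta_2/\theta_1=T_1=T_1'$, contradicting Lemma~\ref{lem:nev}.$2^o$. So $w_1=w_1'$. The relations $\pi_j(\Phi)=F_j(w_j)$ and $\Phi_3\ge0$ now give $\Phi=\Phi'$. By \eqref{eq:crit} the two solutions coincide, a contradiction.
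\end{proof}

Put
\[
E_0=\{s+\qi t:\mu_1(\{s\})+\mu_2(\{t\})\ge1\},\qquad \cU=\bC\setminus(E_0\cup E_\infty).
\]
The set $E_0$ is finite, because neither $\mu_j$ is a point mass. So $\cU$ is open and has countable complement. By \eqref{eq:coord}, a solution at $(s,t,0)$ with $\Phi=0$ must be $(se_1,te_2)$. By Lemma~\ref{lem:nev}.$3^o$, such a solution exists exactly when $s+\qi t\in E_0$.

\begin{proposition}\label{prop:C1}
Assume \eqref{eq:H}. For $z\in\cU$ there is a unique solution at $(z,0)$. It depends continuously on $z$, and it has $\Phi\ne0$. Moreover $L\in C^1(\cU)$, and
\[
\cG:=\partial_sL-\qi\,\partial_tL=\frac{\Phi_1-\qi\Phi_2}{|\Phi|^2}.
\]
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:exist}--\ref{lem:unique} give existence and uniqueness. They also show that solutions at $Z_n\to(z,0)$ converge to the solution at $(z,0)$. We have $\Phi\neq0$ because $z\notin E_0$. Hence $\nabla_zL(\cdot,\ee)$ converges to $(\Phi_1,\Phi_2)/|\Phi|^2$ locally uniformly on $\cU$. Since $L(\cdot,\ee)\downarrow L$ and $L$ is finite almost everywhere, the assertion follows.
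\end{proof}

\section{Formula for the density}\label{sec:density}

In this section and the next we assume \eqref{eq:H}.

\subsection{Properties of $h$}
Fix $j$ and $w\in\bC^+$, and drop the index $j$. Define a probability measure $\nu$ and an angle $\phi(u)\in(0,\pi)$ by
\[
d\nu(u)=\frac{d\sigma(u)}{T|u-w|^2},\qquad e^{\qi\phi(u)}=\frac{|u-w|}{u-w}.
\]
Put
\[
\kappa=\frac{k'(w)}{T}=\int e^{2\qi\phi}d\nu,\qquad
\tau=\int\sin^2\phi\,d\nu>0,\qquad R=\frac1{1-\kappa}.
\]
Here $|\kappa|\le1$ and $\Re(1-\kappa)=2\tau$. Using $\theta T=1-\theta$, we find
\begin{equation}\label{eq:Lambda}
1-\theta F'=(1-\theta)(1-\kappa)\ne0,\qquad \Lambda=\frac{R-1+\theta}{\theta(1-\theta)},
\end{equation}
\begin{equation}\label{eq:R}
\Re R=2\tau|R|^2=\frac12+\frac{1-|\kappa|^2}{2|1-\kappa|^2}.
\end{equation}
If $\sigma$ is not a point mass, then $|\kappa|<1$. On $\cD$ we therefore have
\begin{equation}\label{eq:P}
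P=\frac{\Re R_1+\Re R_2-1}{\theta_1\theta_2}>0 .
\end{equation}

\begin{proposition}\label{prop:inside}
A point $z$ lies in $\cM$ if and only if there is a solution at $(z,0)$ with $\Phi_3>0$. The set $\cM$ is open, and $h:\cD\to\cM$ is a bijection with real analytic inverse. On $\cM\cap\cU$ we have $\nabla L=(\xi_1,\xi_2)$. On $\cM$ we have
\begin{equation}\label{eq:hess}
\begin{aligned}
\partial_s\xi_1&=(Q_1\eta_1-P_2\xi_1)^2/P+P_1\eta_1^2-P_2\xi_1^2,\\
\partial_t\xi_2&=(Q_2\eta_2-P_1\xi_2)^2/P+P_2\eta_2^2-P_1\xi_2^2,\\
\partial_t\xi_1=\partial_s\xi_2&=-(P_1\xi_1+Q_1\eta_1)(P_2\xi_2+Q_2\eta_2)/P .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
A solution at $(z,0)$ with $\Phi_3>0$ has $w_j\in\bC^+$ and $\theta_1+\theta_2=1$, by \eqref{eq:coord}. It also has $|F_1|=|F_2|=|\Phi|$ and $\xi_j=\Phi_j/|\Phi|^2$. By \eqref{eq:sym} and \eqref{eq:crit}, it follows that $(w_1,w_2)\in\cD$ and $h(w_1,w_2)=z$.

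Conversely, a point of $\cD$ determines a vector $\Phi$ with $\pi_j(\Phi)=F_j(w_j)$ and $\Phi_3>0$. The first two formulas in \eqref{eq:crit}, with $s+\qi t=h(w_1,w_2)$, then define a solution with $\pi_j(\omega_j)=w_j$. So $h$ is injective by Lemma~\ref{lem:unique}. The formula for $\nabla L$ follows from Proposition~\ref{prop:C1}.

Near a point of $\cD$, consider the equations
\[
w_1=s+\theta F_1(w_1),\qquad w_2=t+(1-\theta)F_2(w_2),
\]
with real parameters $s,t,\theta$. By \eqref{eq:Lambda} they determine $w_1,w_2$ as real analytic functions of the parameters. Taking imaginary parts shows that $\theta_1=\theta$ and $\theta_2=1-\theta$. Differentiation gives
\[
d\log F_1=\Lambda_1(G_1\,ds+d\theta),\qquad d\log F_2=\Lambda_2(G_2\,dt-d\theta).
\]
The $\theta$-derivative of $\log|F_1|-\log|F_2|$ is thus $P>0$. So the equation $|F_1|=|F_2|$ determines $\theta$ as a real analytic function of $(s,t)$, and
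\[
P\,d\theta=-\Re(\Lambda_1G_1)\,ds+\Re(\Lambda_2G_2)\,dt .
\]
Hence $\cM$ is open and $h^{-1}$ is real analytic. From $dG_j=-G_j\,d\log F_j$ we obtain
\[
\partial_s\xi_1=-\Re(\Lambda_1G_1^2)+\frac{(\Re(\Lambda_1G_1))^2}{P},\qquad
\partial_t\xi_1=-\frac{\Re(\Lambda_1G_1)\Re(\Lambda_2G_2)}{P},
\]
and symmetric formulas for $\xi_2$. Now $\Re(\Lambda_jG_j)=P_j\xi_j+Q_j\eta_j$ and $\Re(\Lambda_jG_j^2)=P_j(\xi_j^2-\eta_j^2)+2Q_j\xi_j\eta_j$. Completing the square gives \eqref{eq:hess}.
\end{proof}

Adding the first two lines of \eqref{eq:hess} and using \eqref{eq:sym}, we see that $\partial_s\xi_1+\partial_t\xi_2=2\pi f$, with $f$ as in \eqref{eq:density}. In particular,
\begin{equation}\label{eq:inside}
\mu_a=f\,ds\,dt\ \text{ on }\cM\cap\cU,\qquad f>0\ \text{ on }\cM .
\end{equation}

\subsection{A bound up to the boundary}

\begin{proposition}\label{prop:bound}
If $\mathcal K\subset\cU$ is compact, then the derivatives in \eqref{eq:hess} are bounded on $\mathcal K\cap\cM$.
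\end{proposition}

\begin{proof}
The constants $c,C>0$ below are independent of the point of $\mathcal K\cap\cM$. By Proposition~\ref{prop:C1} and Lemma~\ref{lem:compact}, the quantities $|w_j|$, $|G_j|$, $T_j$ and $1/\theta_j$ are bounded. Write $r_j=\Im w_j$. Then
\[
\eta_j=\frac{|G_j|^2r_j}{\theta_j}\le Cr_j,\qquad
\tau_j=\frac{r_j^2}{T_j}\int\frac{d\sigma_j(u)}{|u-w_j|^4}\ge c\,r_j^2 .
\]
So $\eta_j^2\le C\tau_j$.

We next show that $P\ge c$. Choose $j$ such that $\sigma_j$ is not a point mass, and drop this index. Choose a bounded interval $I$ containing two points of $\supp\sigma$ in its interior. For all $u\in\bR$,
\[
\int\frac{(u-u')^2}{|u'-w|^2}\,d\nu(u')\ge c\int_I(u-u')^2\,d\sigma(u')\ge c'>0 .
\]
Since $\sin^2(\phi(u)-\phi(u'))=\sin^2\phi(u)\cdot(u-u')^2/|u'-w|^2$, this gives
\[
1-|\kappa|^2=2\iint\sin^2(\phi(u)-\phi(u'))\,d\nu(u)\,d\nu(u')\ge2c'\tau .
\]
On the other hand, $|1-\kappa|^2\le2\Re(1-\kappa)=4\tau$. So \eqref{eq:R} gives $\Re R\ge\frac12+c'/4$ for this index, while $\Re R\ge\frac12$ for the other. By \eqref{eq:P} we get $P\ge c$, and then $\Re R_j\le CP$ for both indices.

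By \eqref{eq:R} we have $\tau_j|R_j|\le\frac12$ and $\tau_j|R_j|^2=\frac12\Re R_j$. By \eqref{eq:Lambda}, and since $|R_j|\ge\frac12$, we have $|\Lambda_j|\le C|R_j|$. Altogether,
\[
|P_j|\le CP,\qquad \eta_j^2|\Lambda_j|\le C,\qquad \eta_j^2|\Lambda_j|^2\le CP .
\]
Recall that $|\xi_1|<\eta_2$ and $|\xi_2|<\eta_1$. The last two estimates then bound the first two lines of \eqref{eq:hess}. In the third line, the products $P_1\xi_1P_2\xi_2$ and $Q_1\eta_1Q_2\eta_2$ have modulus at most $\eta_1|\Lambda_1|\,\eta_2|\Lambda_2|\le CP$. Finally $|P_1\xi_1Q_2\eta_2|\le|P_1|\,\eta_2^2|\Lambda_2|\le CP$, and the remaining product is symmetric to this one.
\end{proof}

\section{The Brown measure outside $\cM$}\label{sec:outside}

Put $\cN=\cU\setminus\cM$. For $z\in\cN$ the solution at $(z,0)$ has $\Phi_3=0$, so $\omega_1,\omega_2,\Phi$ lie in $\bR^2$, which we identify with $\bC$. Write $\omega_1=\lambda_1$ and $\omega_2=\qi\lambda_2$. Then $T_j(\lambda_j)=T_j(w_j)$, and the system becomes
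\begin{equation}\label{eq:flat}
\lambda_1=z+\qi k_2(\lambda_2),\qquad \qi\lambda_2=z+k_1(\lambda_1),\qquad
\Phi=F_1(\lambda_1)=\qi F_2(\lambda_2).
\end{equation}
Moreover $\cG=1/\Phi$ on $\cN$.

\begin{lemma}\label{lem:holo}
The restrictions of $\lambda_1,\lambda_2$ and $\cG$ to $\cN$ are complex differentiable at every non-isolated point of $\cN$.
\end{lemma}

\begin{proof}
For $z,z'\in\cN$ put $D_j=k_j[\lambda_j',\lambda_j]$. Subtracting the equations \eqref{eq:flat} at $z$ and $z'$ gives
\begin{gather*}
(1-D_1D_2)(\lambda_1'-\lambda_1)=(1+D_2)(z'-z),\\
(1-D_1D_2)\,\qi(\lambda_2'-\lambda_2)=(1+D_1)(z'-z).
\end{gather*}
As $z'\to z$, we have $D_j\to d_j:=k_j[\lambda_j,\lambda_j]$, by Lemmas~\ref{lem:nev} and~\ref{lem:compact}. Since $\Phi=\lambda_1+\qi\lambda_2-z$, it suffices to show that $d_1d_2\ne1$.

Suppose that $d_1d_2=1$. Then $T_1T_2=1$ and $|d_j|=T_j$. If, say, $\sigma_2$ is not a point mass, Lemma~\ref{lem:nev}.$2^o$ shows that $\lambda_2$ is real. So $d_2=T_2$, hence $d_1=T_1$, and the same lemma shows that $\lambda_1$ is real. By \eqref{eq:flat}, $\Phi$ is then both real and purely imaginary. This contradicts $\Phi\ne0$.
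\end{proof}

\begin{proposition}\label{prop:outside}
We have $\mu_a(\cN)=0$.
\end{proposition}

\begin{proof}
Fix $z\in\cN$. For $z'$ close to $z$, let $z''$ be a point of $\cN$ nearest to $z'$. The segment from $z'$ to $z''$, with $z''$ removed, lies in $\cM$. By Proposition~\ref{prop:bound} and the continuity of $\cG$, we get $|\cG(z')-\cG(z'')|\le C\dist(z',\cN)$. Also $|z''-z|\le2|z'-z|$. Lemma~\ref{lem:holo} therefore gives a constant $b\in\bC$ such that
\[
\cG(z')=\cG(z)+b(z'-z)+O\bigl(\dist(z',\cN)\bigr)+o(|z'-z|).
\]
Let $D(z,r)$ be the open disc of radius $r$ about $z$. As $L$ is $C^1$ on $\cU$, Green's formula gives, for small $r$,
\[
\mu_a(D(z,r))=\Re\frac1{2\pi\qi}\oint_{|z'-z|=r}\cG(z')\,dz'.
\]
The affine part of $\cG$ integrates to zero. Hence $\mu_a(D(z,r))=O(r^2)$ at every $z\in\cN$. At a Lebesgue density point of $\cN$ we have $\dist(z',\cN)=o(|z'-z|)$, and so $\mu_a(D(z,r))=o(r^2)$.

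By the differentiation theorem for measures \cite[Chapter 7]{Rudin}, the singular part of $\mu_a$ is carried by the points where $\mu_a(D(z,r))/r^2\to\infty$. So it gives no mass to $\cN$. By the same theorem, the density of the absolutely continuous part vanishes almost everywhere on $\cN$.
\end{proof}

\section{The atoms and the spectrum}\label{sec:atoms}

\begin{proposition}\label{prop:atoms}
Let $z=s+\qi t$ and $m=\max\{\mu_1(\{s\})+\mu_2(\{t\})-1,0\}$. Then $\mu_a(\{z\})=m$, whether or not \eqref{eq:H} holds.
\end{proposition}

\begin{proof}
The projection $e=1_{\{s\}}(x)\wedge1_{\{t\}}(y)$ has trace at least $m$. It reduces $a$, and $ae=ze$. Hence $\mu_a(\{z\})\ge m$.

For the converse, put $Z=(s,t,0)$. We claim that
\begin{equation}\label{eq:flux}
\limsup_{Z'\to Z,\ \ee'>0}\langle Z'-Z,\nabla L(Z')\rangle\le m .
\end{equation}
Take a sequence $Z'\to Z$ and the solutions given by Lemma~\ref{lem:exist}. If $|\Phi|$ stays away from $0$, the inner product tends to $0$. So suppose that $\Phi\to0$. By \eqref{eq:coord} the solutions converge to $(se_1,te_2)$. By Lemma~\ref{lem:compact} the $T_j$ stay bounded, and the limit is a solution with $F_1(s)=F_2(t)=0$. From $Z'-Z=(\omega_1-se_1)+(\omega_2-te_2)-\Phi$ we get
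\[
\frac{\langle Z'-Z,\Phi\rangle}{|\Phi|^2}
=\Re\frac{w_1-s}{F_1(w_1)}+\Re\frac{w_2-t}{F_2(w_2)}-1 .
\]
By Lemma~\ref{lem:nev}, $(w_1-s)/F_1(w_1)=(1+k_1[w_1,s])^{-1}\to\mu_1(\{s\})$. The second term similarly tends to $\mu_2(\{t\})$. This proves \eqref{eq:flux}.

Since $\partial_\ee L\ge0$, the bound \eqref{eq:flux} also holds for the horizontal part of the inner product. Given $\gamma>0$, Green's formula then gives $\mu_{a,\ee}(D(z,r))\le m+\gamma$ for all small $r$ and $\ee$. Letting $\ee\to0$ yields $\mu_a(\{z\})\le m+\gamma$.
\end{proof}

\begin{proposition}\label{prop:spec}
If \eqref{eq:H} holds and $x,y$ are bounded, then $\spec(a)=\supp\mu_a$.
\end{proposition}

\begin{proof}
We first show that $z_0-a$ is invertible for $z_0\in\cU\setminus\cl(\cM)$. By Lemma~\ref{lem:holo}, $\lambda_1$ and $\lambda_2$ are holomorphic near $z_0$. Neither is constant. Indeed, if $\lambda_1$ were constant, then by \eqref{eq:flat} the function $F_2$ would be constant on an open set, and similarly for $\lambda_2$.

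So each $\lambda_j$ is an open map, and by Lemma~\ref{lem:compact} the function $T_j$ is bounded in a neighborhood of $\lambda_j(z_0)$. Since $\Im k_j(w)=T_j(w)\Im w$, Stieltjes inversion shows that $\lambda_j(z_0)\notin\supp\sigma_j$. Then $F_j$ is holomorphic and nonzero near $\lambda_j(z_0)$, and real on the real axis there. Therefore $\lambda_j(z_0)\notin\supp\mu_j$.

The function $\Psi(z)=(u-\lambda_1(z))^{-1}(v-\lambda_2(z))^{-1}$ is holomorphic near $z_0$ with values in $L^2(\sigma_1\otimes\sigma_2)$. It satisfies $\|\Psi\|^2=T_1T_2\le1$ and $\nabla^2\|\Psi\|^2=4\|\Psi'\|^2$. Suppose that $T_1T_2=1$ at $z_0$. By the maximum principle, $\Psi$ is then constant. So $(u-\lambda_1)(v-\lambda_2)$ is independent of $z$ for all $u\in\supp\sigma_1$ and $v\in\supp\sigma_2$. One of these supports contains two points, and subtracting the corresponding identities shows that some $\lambda_j$ is constant. This is impossible, so $T_1T_2<1$ at $z_0$.

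We now use a factorization from \cite{Leh}. At $z_0$ put
\[
c_1=1-F_1(\lambda_1)(\lambda_1-x)^{-1},\qquad c_2=1-F_2(\lambda_2)(\lambda_2-y)^{-1}.
\]
These elements are $*$-free and centered. Moreover
\[
\|c_j\|_2^2=|F_j(\lambda_j)|^2\int|\lambda_j-u|^{-2}\,d\mu_j(u)-1=T_j .
\]
By \eqref{eq:flat},
\[
\qi(\lambda_1-x)(1-c_1c_2)(\lambda_2-y)=\Phi\cdot(z_0-a).
\]
The spectral radius of a product of two $*$-free centered elements is the product of their $L^2$-norms \cite[Proposition 4.1]{HL}. For $c_1c_2$ it equals $\sqrt{T_1T_2}<1$. Hence $z_0-a$ is invertible.

By \eqref{eq:inside} we have $\cl(\cM)\subseteq\supp\mu_a$, and always $\supp\mu_a\subseteq\spec(a)$. So $\spec(a)\setminus\supp\mu_a$ is a relatively open subset of $\spec(a)$ contained in the countable set $\bC\setminus\cU$. If it is nonempty, then by Baire's theorem it contains an isolated point $z_0$ of $\spec(a)$. Integrating $\varphi((z-a)^{-1})$ around $z_0$ shows that $\mu_a(\{z_0\})$ is the trace of the Riesz idempotent at $z_0$. This trace is positive because $\varphi$ is faithful, contradicting $z_0\notin\supp\mu_a$.
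\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part $1^o$ is Proposition~\ref{prop:atoms}. Part $2^o$ is Proposition~\ref{prop:inside} together with \eqref{eq:P}. The plane is the disjoint union of $\cM\cap\cU$, of $\cN$, and of a countable set containing $E_0$. So $3^o$ follows from \eqref{eq:inside}, Proposition~\ref{prop:outside} and $1^o$. Part $4^o$ follows from $3^o$ and Proposition~\ref{prop:spec}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poisson}]
The only possible atom of $\mu_2$ is at $0$, with mass $\max\{1-p,0\}$. This gives the atoms of $\mu_a$. It remains to compare the two parametrizations.

For $w\in\bC^+$, the number $g=G_2(w)$ solves the quadratic equation $w=1/g+p/(1-g)$. This equation has no real root, and for large $w$ it has one root in each half-plane. So $G_2(w)$ is always its only root in $\bC^-$. Taking imaginary parts gives $\theta_2=1-p|g|^2/|1-g|^2$. Conversely, every $g\in\bC^-$ for which this expression is positive is a value of $G_2$ on $\bC^+$.

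To $(\alpha,\beta,\delta)$ with $\delta>0$ we attach
\[
w_1=\alpha+\qi\sqrt{\beta^2+\delta^2},\qquad g=\beta\mathsf T-\qi\sqrt{\mathsf S^2+\delta^2\mathsf T^2}.
\]
Since $G_1(w_1)=\mathsf S-\qi\mathsf T\Im w_1$, this is a bijection onto the pairs $(w_1,g)\in\bC^+\times\bC^-$ with $|g|=|G_1|$ and $|\Re g|<\eta_1$. We have $|1-g|^2=\mathsf D$ and $\theta_1=|g|^2/\mathsf T$. So the condition $\theta_1+\theta_2=1$ is equivalent to $\mathsf D=p\mathsf T$, and this identifies $\cD$ with $\cD_p$. Under this identification,
\[
s=h_1=\alpha-\frac{\mathsf S}{\mathsf T},\qquad
t=h_2=\frac{\theta_1}{g}+\frac p{1-g}=\frac{\overline g+(1-\overline g)}{\mathsf T}=\frac1{\mathsf T}.
\]
Thus $h=h_p$, $\xi_1=(\alpha-s)/t$ and $\xi_2=\beta/t$. The stated formula is $2\pi f=\partial_s\xi_1+\partial_t\xi_2$.
\end{proof}

\section{Convergence of the eigenvalue distribution}\label{sec:rm}

We prove Theorem~\ref{thm:rm} by conjugating the two summands with invertible matrices close to the identity. A small Brownian conjugation regularizes the determinant, in the spirit of \'Sniady \cite{Sn}. We then remove the regularization by convexity in a complex parameter. This last device is the one used for GUE matrices in \cite{CKMYZ}, transferred here to the unitary group.

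In this section $L$ refers to $a_1+a_2$. We may work with $A_1+A_2$, where $A_j=U_jA_{j,N}U_j^*$ and $U_1,U_2$ are independent Haar unitaries. Let $m_j(\lambda)$ be the trace of the kernel projection of $a_j-\lambda$. Then $m_j(\lambda)\le\mu_{a_j}(\{\lambda\})$, and $\max_\lambda m_j(\lambda)<1$ because $a_j$ is not a scalar. Hence
\[
E=\{\lambda_1+\lambda_2:m_1(\lambda_1)+m_2(\lambda_2)\ge1\}
\]
is finite. Fix a continuous probability density $\psi$ with compact support in $\bC\setminus E$. For a pair $V=(V_1,V_2)$ of invertible matrices and $\ee\ge0$, put
\[
A_j^V=V_jA_jV_j^{-1},\qquad M=A_1^V+A_2^V-z,
\]
\[
\ell(V,z,\ee)=\frac1{2N}\log\det(M^*M+\ee^2),\qquad
J(V,\ee)=\int\psi(z)\,\ell(V,z,\ee)\,d^2z .
\]
For $\|V_j-1\|\le\frac12$ and $\ee\le2$, the quantity $J$ is bounded uniformly in $N$. The lower bound holds because $\int\psi(z)\log|z-\lambda|\,d^2z$ is bounded below in $\lambda$. For $\ee>0$, asymptotic freeness \cite{Voi} gives $\ell(1,z,\ee)\to L(z,\ee)$ in probability. Hence
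\[
\bE J(1,\ee)\to I(\ee):=\int\psi(z)L(z,\ee)\,d^2z\qquad(\ee>0).
\]

\begin{lemma}\label{lem:angle}
There is $c>0$ such that, with probability tending to $1$,
\begin{equation}\label{eq:angle}
\|(A_1-\lambda_1)u\|+\|(A_2-\lambda_2)u\|\ge c
\end{equation}
for all unit vectors $u$ and all $\lambda_1,\lambda_2\in\bC$ with $\lambda_1+\lambda_2\in\supp\psi$.
\end{lemma}

\begin{proof}
Only a compact set of pairs $(\lambda_1,\lambda_2)$ matters, and the left-hand side is Lipschitz in the pair. So it suffices to treat one pair. Since $m_1(\lambda_1)+m_2(\lambda_2)<1$, there are $r>0$ and $\alpha_1,\alpha_2>0$ with $\alpha_1+\alpha_2<1$ and the following property. For large $N$, the projection $1_{[0,r]}(|A_{j,N}-\lambda_j|)$ is dominated by a deterministic projection of rank $\lfloor\alpha_jN\rfloor$. Let $\Pi_j$ be the conjugate of the latter by $U_j$.

By strong asymptotic freeness \cite{CM}, $\|\Pi_1\Pi_2\|$ converges to the norm of the product of two free projections of traces $\alpha_1,\alpha_2$. That norm is $\sqrt{\alpha_1(1-\alpha_2)}+\sqrt{\alpha_2(1-\alpha_1)}<1$. The left-hand side of \eqref{eq:angle} is at least
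\[
r\|(1-\Pi_1)u\|+r\|(1-\Pi_2)u\|\ge r(1-\|\Pi_1\Pi_2\|).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:reg}
For every small $\delta>0$ there are random pairs $V$, independent of $(U_1,U_2)$, with $\|V_j-1\|\le\delta$ and
\[
\liminf_{N\to\infty}\bE J(V,0)\ge I(0)-C\delta^2 .
\]
The constant $C$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
Fix $U_1,U_2$ for which \eqref{eq:angle} holds. Let $\|V_j-1\|\le\delta$ and $z\in\supp\psi$. For a unit vector $u$, put $\lambda_j=u^*A_j^Vu$ and $d_j(u)=\|(1-uu^*)A_j^Vu\|$. Then $|\lambda_1+\lambda_2-z|\le\|Mu\|$. Applying \eqref{eq:angle} to the pair $(\lambda_1,z-\lambda_1)$ gives
\[
c\le d_1(u)+d_2(u)+\|Mu\|+C\delta .
\]
For small $\delta$, it follows that $d_1(u)+d_2(u)\ge c/2$ whenever $\|Mu\|\le c/4$.

Let $s_n$ be the singular values of $M$, with right and left singular vectors $u_n,v_n$. For $\ee>0$ put $r_n=(s_n^2+\ee^2)^{-1}$. Along a holomorphic curve of matrices with derivative $\dot M$, one has
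\begin{align*}
\partial\overline\partial\log\det(M^*M+\ee^2)
&=\ee^2\Tr\bigl((M^*M+\ee^2)^{-1}\dot M^*(MM^*+\ee^2)^{-1}\dot M\bigr)\\
&=\ee^2\sum_{m,n}r_mr_n|v_n^*\dot Mu_m|^2 .
\end{align*}
Varying $V_j$ in the direction $\dot V_j$ gives $\dot M=[\dot V_jV_j^{-1},A_j^V]$, and so $v^*\dot Mu=\Tr(\dot V_jV_j^{-1}[A_j^V,uv^*])$. Let $\mathcal L=\frac1N\sum\partial\overline\partial$, where the sum runs over all entries of $V_1$ and $V_2$. Then
\[
\mathcal L\ell=\frac{\ee^2}{2N^2}\sum_{m,n}r_mr_n\sum_{j=1}^2\bigl\|V_j^{-1}[A_j^V,u_mv_n^*]\bigr\|_{\mathrm{HS}}^2 .
\]
Multiplying on the left by $1-uu^*$ shows that $\|[A_j^V,uv^*]\|_{\mathrm{HS}}\ge d_j(u)$ for unit vectors $u,v$. We keep only the indices $m$ with $s_m\le c/4$, and note that $\partial_\ee\ell=\frac\ee N\sum_n r_n$. This gives
\[
\mathcal L\ell\ge c'\,\partial_\ee\ell\,\bigl(\partial_\ee\ell-16\ee/c^2\bigr),
\]
with $c'>0$ depending only on $c$. Consequently $(\mathcal L-\partial_\ee)J\ge-C$ for $0<\ee\le2$.

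Let $V_j(t)=1+\mathsf G_j(t)$, where the entries of $\mathsf G_1,\mathsf G_2$ are independent complex Brownian motions of variance $t/N$, independent of $(U_1,U_2)$. This process has generator $\mathcal L$. Put $t_0=\delta^2/9$, and let $t_1$ be the minimum of $t_0$ and the first time at which some $\|\mathsf G_j(t)\|$ reaches $\delta$. We have $\|\mathsf G_j(t_0)\|\to2\sqrt{t_0}$ in $L^1$. Doob's inequality for the submartingale $(\|\mathsf G_j(t)\|-\frac52\sqrt{t_0})^+$ therefore shows that $\mathbb P(t_1<t_0)\to0$.

Apply It\^o's formula to $J(V(t),\ee+t_0-t)$ up to time $t_1$, and let $\ee\downarrow0$. Since $J$ is bounded, we obtain
\[
\bE_{\mathsf G}J(V(t_1),0)\ge J(1,t_0)-Ct_0-C\,\mathbb P(t_1<t_0).
\]
Now average over $U_1,U_2$, using Lemma~\ref{lem:angle} and the boundedness of $J$. As $I(t_0)\ge I(0)$, the pair $V=V(t_1)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rm}]
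Take $V$ from Lemma~\ref{lem:reg}. Write $V_j=e^{H_j}W_j$, with $W_j$ unitary, $H_j$ Hermitian and $\|H_j\|\le2\delta$. Conditionally on $V$, consider
\[
q(\zeta)=\bE_{U_1,U_2}\,J\bigl((e^{\zeta H_1},e^{\zeta H_2}),0\bigr),\qquad\zeta\in\bC .
\]
This function is continuous and subharmonic. By invariance of Haar measure it depends only on $\Re\zeta$, and $q(1)=\bE_{U_1,U_2}J(V,0)$. Hence $q$ is convex on $\bR$, and $q(0)\ge2q(1)-q(2)$.

For $\ee>0$, the function $\ell$ is $1/\ee$-Lipschitz in $M$ for the operator norm. So $q(2)\le\bE J(1,\ee)+C\delta/\ee$. Averaging over $V$ gives
\[
\liminf_{N\to\infty}\bE J(1,0)\ge2I(0)-I(\ee)-C\delta^2-C\delta/\ee .
\]
Let $\delta\to0$ and then $\ee\to0$. With $\ell_N(z)=\ell(1,z,0)$, we get
\[
\liminf_{N\to\infty}\bE\int\psi\,(\ell_N-L)\,d^2z\ge0 .
\]
On the other hand, $\ell_N(z)\le\ell(1,z,\ee)\to L(z,\ee)$ for every $\ee>0$. This implies $\bE\int\psi\,(\ell_N-L)^+d^2z\to0$. Therefore $\bE\int\psi\,|\ell_N-L|\,d^2z\to0$.

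The functions $\ell_N$ are logarithmic potentials of probability measures supported in a fixed disc, so they are uniformly bounded in $L^2_{\mathrm{loc}}$. Since $E$ is finite and $\psi$ was arbitrary, $\ell_N\to L$ in $L^1_{\mathrm{loc}}(\bC)$ in mean. Taking Laplacians completes the proof.
\end{proof}

\end{document}
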